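\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Cau}{{\mathcal C}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{The Shapiro--Shields theorem in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By correcting a Lagrange series that barely fails to converge, we prove that a sequence in the unit ball of $\C^n$ is interpolating for the Hardy space $H^p$, $1<p<\infty$, if and only if it is dual bounded in $H^p$. This settles the endpoint problem left open by Amar. The same holds in the weighted Bergman spaces. The corresponding statement holds in the Fock spaces of $\C^n$ exactly when $p\le 2n/(2n-1)$, and it fails in the Hardy spaces of the bidisc for $2<p\le\infty$.
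\end{abstract}
\maketitle

\section{Introduction}
Suppose that we can interpolate, with uniform control of the norms, all data supported at a single point of a sequence $\Lambda$. We want to know whether we can then interpolate all data of the natural size. We will study this question in several spaces, but we explain it first for the Hardy spaces of the ball, which are our main concern.

Let $\B$ be the unit ball of $\C^n$ and put $d(z)=1-|z|^2$. For $1\le p<\infty$ the Hardy space is
$$H^p(\B)=\Bigl\{f\in H(\B):\|f\|_p^p=\sup_{r<1}\int_{\partial\B}|f(r\zeta)|^p\,d\nu(\zeta)<\infty\Bigr\},$$
where $\nu$ is normalised surface measure. We write $\one_\lambda$ for the sequence on $\Lambda$ that equals $1$ at $\lambda$ and $0$ elsewhere.

\begin{defn}
A sequence $\Lambda\subset\B$ is \textit{interpolating for $H^p(\B)$} if, whenever
$$\sum_{\lambda\in\Lambda}|c_\lambda|^pd(\lambda)^n<\infty,$$
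some $f\in H^p(\B)$ satisfies $f|\Lambda=c$. It is \textit{weakly interpolating}, or \textit{dual bounded}, if there are functions $g_\lambda\in H^p(\B)$ with $g_\lambda|\Lambda=\one_\lambda$ and $\sup_\lambda d(\lambda)^{-n}\|g_\lambda\|_p^p<\infty$.
\end{defn}

Interpolating sequences are always weakly interpolating. For $n=1$, factoring out a Blaschke product shows that weak interpolation is the same as Carleson's condition \cite{Ca}
\begin{equation}\label{carleson}
\inf_{\lambda\in\Lambda}\prod_{\lambda'\ne\lambda}\Bigl|\frac{\lambda-\lambda'}{1-\overline\lambda\lambda'}\Bigr|>0.
\end{equation}
The theorem of Shapiro and Shields \cite{ShSh} therefore says that the two notions coincide in the disc. Schuster and Seip \cite{SS1,SS2} proved the same for the Bergman spaces of the disc and, when $p\le2$, for the Fock spaces of the plane.

These proofs depend on dividing out zeros. For $n>1$ this tool is missing, and the interpolating sequences for $H^p(\B)$ even depend on $p$ \cite{Am78}. Amar showed that the theorem survives with a loss in the exponent.

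\begin{thm}[\cite{Am08,Am09}]\label{amar}
If $\Lambda$ is weakly interpolating for $H^p(\B)$ and $1\le q<p$, then $\Lambda$ is interpolating for $H^q(\B)$, with a bounded linear extension operator.
\end{thm}

These papers leave open whether one may take $q=p$, and as far as we know the problem has remained open for every $n>1$ and $1<p<\infty$. For $p=2$ it asks whether a uniformly minimal sequence of normalised Szeg\H{o} kernels must be a Riesz sequence. In the Hardy spaces our main result reads as follows.

\begin{thm}\label{hardy}
Let $n\ge1$ and $1<p<\infty$. A sequence is interpolating for $H^p(\B)$ if and only if it is weakly interpolating for $H^p(\B)$. In that case
\begin{itemize}
\item the interpolation can be carried out by a bounded linear operator, and
\item the sequence is also interpolating for $H^q(\B)$ for some $q>p$.
\end{itemize}
\end{thm}

The plan of the proof has a parallel in the work of Buckley, Massaneda and Ortega-Cerd\`a \cite{BMO} on lattices of critical density in Fock spaces, which in turn follows Levin \cite[Lecture 21]{Le}. On such a lattice the Lagrange series $\sum c_\lambda g_\lambda$ narrowly fails to converge. They correct it term by term and express the cost of the correction through discrete Cauchy and Beurling--Ahlfors transforms. They estimate the latter by means of the continuous singular integral.

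We treat the endpoint of Theorem~\ref{amar} as a borderline case of the same kind. The cost of our correction is the trace on $\Lambda$ of a Cauchy transform. In \cite{BMO} the cost becomes an extra condition on the data, whereas here it can be made into an operator of small norm. The correction itself differs from theirs: we replace $g_\lambda$ by the Cauchy transform of $g_\lambda|g_\lambda|^{-\varepsilon}$, a device taken from the commutator estimates of Rochberg and Weiss \cite{RW} and of Iwaniec and Sbordone \cite{IS}. Each term then carries an error of order $\varepsilon$, while summing the series costs only a factor $\varepsilon^{-1+1/p}$.

The proof applies equally to the weighted Bergman spaces of the ball. We also find the exact range of validity of the result in the Fock spaces of $\C^n$, where the Lagrange formula and the cancellation phenomenon of \cite{BMO} supply the counterexample, and we show that it fails in the bidisc. Earlier work on interpolation in these three settings can be found in \cite{JMT}, \cite{MT} and \cite{BCL} respectively.

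Section~2 collects the background and a summation lemma, and Section~3 gives the full statements. Section~4 deals with Lagrange series on products of critical lattices, and Section~5 with the corrected Lagrange functions in the ball. The theorems are proved in Section~6.

Throughout, $p'$ is the exponent conjugate to $p$ and $V$ is Lebesgue measure. We write $A\lesssim B$ when $A/B$ is bounded above by a constant that does not depend on the variables under discussion, and $A\simeq B$ when also $B\lesssim A$.

\section{Technical Preliminaries}
Apart from Lemma~\ref{sum}, where we need to keep track of a constant, the material in this section is known.

\subsection{The spaces and their interpolating sequences}
For $\alpha>-1$ let $\nu_\alpha$ be the probability measure on $\B$ proportional to $d(z)^\alpha dV(z)$, and let $A^p_\alpha=H(\B)\cap L^p(\nu_\alpha)$. We put $\nu_{-1}=\nu$ and $A^p_{-1}=H^p(\B)$, which we regard as a closed subspace of $L^p(\nu_{-1})$. In both cases we write
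$$s=n+1+\alpha .$$
The Cauchy transform (for $\alpha>-1$, the Bergman projection)
$$\Cau h(z)=\int\frac{h(\zeta)}{(1-\ip z\zeta)^s}\,d\nu_\alpha(\zeta)$$
is a bounded projection of $L^q(\nu_\alpha)$ onto $A^q_\alpha$ for $1<q<\infty$. See \cite[Section 6.3]{Ru} for $\alpha=-1$ and \cite[Chapter 2]{Zh} for $\alpha>-1$.

For an entire function $f$ on $\C^n$ put $f^*(z)=f(z)e^{-\pi|z|^2/2}$. The Fock space $\F^p$, $1\le p\le\infty$, consists of those $f$ for which $\|f\|_p=\|f^*\|_{L^p(V)}$ is finite. Finally $H^p(\D^2)$, $1\le p\le\infty$, is the usual Hardy space of the bidisc. To these three families we attach, respectively, the weights
$$w(z)=d(z)^{s/p},\qquad w(z)=e^{-\pi|z|^2/2},\qquad w(z)=\bigl(d(z_1)d(z_2)\bigr)^{1/p}.$$

\begin{defn}
Let $X^p$ be one of these spaces. A sequence $\Lambda$ is \textit{interpolating for $X^p$} if every $c$ with $(c_\lambda w(\lambda))\in\ell^p$ is the trace on $\Lambda$ of a function in $X^p$. It is \textit{weakly interpolating for $X^p$} if there are $K\ge1$ and functions $g_\lambda\in X^p$ such that
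\begin{equation}\label{weak}
g_\lambda|\Lambda=\one_\lambda\quad\text{and}\quad\|g_\lambda\|_p\le Kw(\lambda),\qquad\lambda\in\Lambda.
\end{equation}
We call the $g_\lambda$ \textit{Lagrange functions}.
\end{defn}

Suppose that $\Lambda$ is interpolating. Apply the closed graph theorem to the map that sends $c$ to the class of its interpolants modulo the functions vanishing on $\Lambda$. This gives a constant $M$ such that an interpolant can always be chosen with
\begin{equation}\label{const}
\|f\|_p\le M\|(c_\lambda w(\lambda))\|_{\ell^p}.
\end{equation}
In particular $\Lambda$ is weakly interpolating. For $p=1$ the converse is immediate, because $\sum c_\lambda g_\lambda$ converges in norm.

\subsection{Carleson measures}
For $a\in\overline\B$ and $t>0$ let
$$Q(a,t)=\{z\in\overline\B:|1-\ip za|<t\}.$$
The function $|1-\ip za|^{1/2}$ satisfies the triangle inequality on $\overline\B$ \cite[Proposition 5.1.2]{Ru}.

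\begin{defn}
A positive Borel measure $\omega$ on $\overline\B$ is \textit{$s$-Carleson} if $\omega(Q(a,t))\lesssim t^s$ for all $a\in\overline\B$ and $t>0$.
\end{defn}

It is enough to test $a\in\partial\B$, since $Q(a,t)\subset Q(a/|a|,2t)$ for $a\neq0$. The measure $\nu_\alpha$ is $s$-Carleson. For $1\le q<\infty$, a measure $\omega$ on $\B$ is $s$-Carleson if and only if $A^q_\alpha$ embeds boundedly in $L^q(\omega)$. This is due to H\"ormander \cite{Ho} when $\alpha=-1$; for $\alpha>-1$ see \cite{CW,ZZ}.

We fix an integer $N>s$ and define
$$\kappa_\lambda(z)=\Bigl(\frac{d(\lambda)}{1-\ip z\lambda}\Bigr)^N .$$
Then $\kappa_\lambda(\lambda)=1$, $|\kappa_\lambda|\le2^N$ on $\overline\B$, and $|\kappa_\lambda|\le2^{-jN}$ outside $Q(\lambda,2^jd(\lambda))$. Summing over $j$, we get for any positive measure $\omega$ that
\begin{equation}\label{max}
\int|\kappa_\lambda v|\,d\omega\lesssim d(\lambda)^s\,\mathcal M_\omega v(\lambda),\qquad\text{where}\quad\mathcal M_\omega v(\lambda)=\sup_{t>d(\lambda)}\frac1{t^s}\int_{Q(\lambda,t)}|v|\,d\omega .
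\end{equation}

To a sequence $\Lambda\subset\B$ we associate the measure
$$\mu=\sum_{\lambda\in\Lambda}d(\lambda)^s\delta_\lambda ,$$
so that the space of data for $A^p_\alpha$ is $\ell^p(\mu)$. We need the following theorem of Thomas.

\begin{thm}[\cite{Th}]\label{thomas}
If $\Lambda$ is interpolating for $H^1(\B)$, then $\sum_\lambda d(\lambda)^n\delta_\lambda$ is $n$-Carleson.
\end{thm}

\begin{lemma}\label{carl}
If $\Lambda$ is weakly interpolating for $A^p_\alpha$, where $1<p<\infty$, then it is weakly interpolating for $A^1_\alpha$ and $\mu$ is $s$-Carleson.
\end{lemma}
\begin{proof}
By \eqref{max} with $v=1$ we have $\|\kappa_\lambda\|_{p'}^{p'}\lesssim\|\kappa_\lambda\|_1\lesssim d(\lambda)^s$. H\"older's inequality gives $\|\kappa_\lambda g_\lambda\|_1\lesssim d(\lambda)^s$, which is the first claim. If $\alpha=-1$ the second claim follows from Theorem~\ref{thomas}.

Let $\alpha>-1$ and let $\varphi_\lambda$ be the involution of $\B$ that exchanges $0$ and $\lambda$. The function $g_\lambda(\varphi_\lambda(z))(1-\ip z\lambda)^{-2s/p}$ equals $1$ at the origin and, by a change of variables, has norm at most $K$. It therefore has no zeros in a fixed ball about the origin. Hence $\Lambda$ is separated in the pseudohyperbolic distance. The sub-mean value inequality on disjoint pseudohyperbolic balls now shows that $A^p_\alpha$ embeds in $L^p(\mu)$.
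\end{proof}

\subsection{Fock spaces and the critical lattice}
For $a\in\C^n$ the map $f\mapsto f(z-a)e^{\pi\ip za-\pi|a|^2/2}$ is an isometry of $\F^p$ that translates $|f^*|$ by $a$. Using it in place of $\varphi_\lambda$ in the last proof, we see that weakly interpolating sequences for $\F^p$ are separated in the Euclidean distance. Together with the sub-mean value inequality, it also gives the Plancherel--P\'olya estimate
\begin{equation}\label{PP}
\Bigl\|\Bigl(\sup_{|z-\beta|\le1}|f^*(z)|\Bigr)_{\beta\in\Gamma^n}\Bigr\|_{\ell^p}\lesssim\|f\|_p,\qquad\text{where }\Gamma=\Z+i\Z .
\end{equation}
The integral operator $P$ with kernel
$$k(z,\zeta)=e^{\pi\ip z\zeta-\pi|z|^2/2-\pi|\zeta|^2/2},\qquad|k(z,\zeta)|=e^{-\pi|z-\zeta|^2/2},$$
is a bounded projection of $L^p(V)$ onto $\{f^*:f\in\F^p\}$.

In our normalisation $\Gamma$ has the critical density in $\C$. Its Weierstrass function $\sigma$ satisfies \cite[p.~108]{SeWa}
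\begin{equation}\label{sigma}
|\sigma(z)|\simeq e^{\pi|z|^2/2}\dist(z,\Gamma),\qquad\text{and hence}\quad|\sigma'(\gamma)|\simeq e^{\pi|\gamma|^2/2}\quad(\gamma\in\Gamma).
\end{equation}

\subsection{A summation lemma}
The boundedness asserted in the next lemma is essentially what lies behind Theorem~\ref{amar}. What matters for us is that the constant blows up more slowly than $(r-q)^{-1}$.

\begin{lemma}\label{sum}
Suppose that $\mu$ and $\omega$ are $s$-Carleson, and let $q<r$ belong to a compact interval $J\subset(1,\infty)$. If $\|u_\lambda\|_{L^r(\omega)}\le d(\lambda)^{s/r}$ for all $\lambda\in\Lambda$, then
$$\Bigl\|\sum_{\lambda\in\Lambda}|c_\lambda\kappa_\lambda u_\lambda|\Bigr\|_{L^q(\omega)}\le\frac{C}{(r-q)^{1/q'}}\,\|c\|_{\ell^q(\mu)},$$
where $C$ depends only on $J$, $N$, $s$ and the two Carleson constants.
\end{lemma}
\begin{proof}
Since $\omega$ is $s$-Carleson, $\mathcal M_\omega$ maps $L^\infty(\omega)$ boundedly into $\ell^\infty$. We check that it is of weak type $(1,1)$.

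Let $F\subset\Lambda$ be a finite set on which $\mathcal M_\omega v>y$. For $\lambda\in F$ choose $t_\lambda$ with $\int_{Q(\lambda,t_\lambda)}|v|\,d\omega>yt_\lambda^s$. Selecting greedily in order of decreasing $t_\lambda$, we find among these sets a disjoint family $Q(\lambda_i,t_i)$ such that every $Q(\lambda,t_\lambda)$ meets some $Q(\lambda_i,t_i)$ with $t_i\ge t_\lambda$. By the triangle inequality $\lambda$ then lies in $Q(\lambda_i,4t_i)$. Therefore
$$\mu(F)\lesssim\sum_it_i^s\le\frac1y\int|v|\,d\omega.$$
The Marcinkiewicz theorem now gives, for $\tau>1$ in a bounded range,
\begin{equation}\label{marc}
\int(\mathcal M_\omega v)^\tau d\mu\lesssim\frac1{\tau-1}\int|v|^\tau d\omega .
\end{equation}

Take $\psi\ge0$ of norm $1$ in $L^{q'}(\omega)$. By H\"older's inequality, the bound $|\kappa_\lambda|^{r'}\lesssim|\kappa_\lambda|$ and \eqref{max},
$$\int|\kappa_\lambda u_\lambda|\psi\,d\omega\le d(\lambda)^{s/r}\Bigl(\int|\kappa_\lambda|^{r'}\psi^{r'}d\omega\Bigr)^{1/r'}\lesssim d(\lambda)^s\bigl(\mathcal M_\omega(\psi^{r'})(\lambda)\bigr)^{1/r'}.$$
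Put $\tau=q'/r'$. We multiply by $|c_\lambda|$, sum, and use H\"older's inequality and \eqref{marc} to get
$$\int\sum_\lambda|c_\lambda\kappa_\lambda u_\lambda|\,\psi\,d\omega\lesssim\|c\|_{\ell^q(\mu)}\Bigl(\int\bigl(\mathcal M_\omega(\psi^{r'})\bigr)^\tau d\mu\Bigr)^{1/q'}\lesssim\frac{\|c\|_{\ell^q(\mu)}}{(\tau-1)^{1/q'}}.$$
Since $\tau-1=\frac{r-q}{r(q-1)}\simeq r-q$, the lemma follows by duality.
\end{proof}

\section{Statement of the main results}
We start with the ball. Theorem~\ref{hardy} is the case $\alpha=-1$ of the following.

\begin{thm}\label{ball}
Let $n\ge1$, $\alpha\ge-1$ and $1<p<\infty$. For a sequence $\Lambda\subset\B$ the following are equivalent.
\begin{itemize}
\item[(a)] $\Lambda$ is weakly interpolating for $A^p_\alpha$.
\item[(b)] $\Lambda$ is interpolating for $A^p_\alpha$.
\item[(c)] There is $p_1>p$ such that, for every $1\le q\le p_1$, restriction to $\Lambda$ is a bounded map from $A^q_\alpha$ onto $\ell^q(\mu)$ and has a bounded linear right inverse.
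\end{itemize}
\end{thm}

Thus the exponents $p\in(1,\infty)$ for which a given sequence is interpolating form an open interval $(1,p_0)$, possibly empty. For $p=2$ condition (a) can be written in terms of the points alone. For a finite set $F\subset\B$ let
$$\Delta(F)=\det\Bigl(\frac{d(\lambda)^{s/2}d(\lambda')^{s/2}}{(1-\ip\lambda{\lambda'})^s}\Bigr)_{\lambda,\lambda'\in F},\qquad\Delta(\emptyset)=1.$$

\begin{cor}\label{gram}
The normalised reproducing kernels of $A^2_\alpha$ at the points of $\Lambda$ form a Riesz sequence if and only if
$$\inf\Bigl\{\frac{\Delta(F)}{\Delta(F\setminus\{\lambda\})}:F\subset\Lambda\text{ finite},\ \lambda\in F\Bigr\}>0 .$$
\end{cor}

Indeed, this quotient of Gram determinants is the squared distance from the kernel at $\lambda$ to the span of the other kernels indexed by $F$, so the condition is (a). For $H^2$ of the disc, Cauchy's determinant formula turns it into \eqref{carleson}.

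In the Fock spaces the answer depends on the dimension.

\begin{thm}\label{fock}
Let $n\ge1$.
\begin{itemize}
\item[(i)] If $1\le p\le\frac{2n}{2n-1}$, then every weakly interpolating sequence for $\F^p$ is interpolating for $\F^p$.
\item[(ii)] If $\frac{2n}{2n-1}<p\le\infty$, then the lattice
$$\Lambda_n=\{\gamma\in\Gamma^n:\re(\gamma_1+\dots+\gamma_n)\in n\Z\}$$
is weakly interpolating for $\F^p$ but not interpolating.
\end{itemize}
\end{thm}

For $n=1$ we recover the range $p\le2$ of \cite{SS2}, and $\Lambda_1$ is the critical lattice of \cite{BMO}. For $n>1$ the Hilbert space $\F^2$ falls under (ii), in contrast with the ball.

Our last result shows that the ball cannot be replaced by the bidisc.

\begin{thm}\label{bidisc}
There is a sequence in $\D^2$ that is weakly interpolating for $H^p(\D^2)$ for all $1\le p\le\infty$, and is not interpolating for $H^p(\D^2)$ for any $2<p\le\infty$.
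\end{thm}

Weakly interpolating sequences for $H^\infty$ are usually called strongly separated. The case $p=\infty$ thus gives a negative answer to the question whether strong separation implies interpolation in $H^\infty(\D^2)$; see \cite{AM1} and \cite[Chapter 9]{AM2}. We do not decide the cases of $H^\infty(\B)$ with $n>1$ and of $H^p(\D^2)$ with $1<p\le2$.

\section{Lagrange series on the critical lattice}
Here we carry two features of \cite{BMO} over to $\Gamma^n$: data with enough cancellation are traces, and every trace has some cancellation. For an entire function $f$ on $\C^n$ we define its normalised trace by
$$Df(\gamma)=\frac{f(\gamma)}{\sigma'(\gamma_1)\cdots\sigma'(\gamma_n)},\qquad\gamma\in\Gamma^n.$$
By \eqref{sigma}, $|Df(\gamma)|\simeq|f^*(\gamma)|$.

\begin{lemma}\label{ext}
Let $a^1,\dots,a^n$ be rapidly decreasing sequences on $\Gamma$ such that
\begin{equation}\label{moments}
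\sum_{\gamma\in\Gamma}a^j_\gamma\gamma^m=0\qquad\text{for }m=0,1,2\text{ and }1\le j\le n,
\end{equation}
and put $a_\gamma=a^1_{\gamma_1}\cdots a^n_{\gamma_n}$ for $\gamma\in\Gamma^n$. If $b\in\ell^p(\Gamma^n)$, where $1\le p\le\infty$, then $a*b=Df$ for some $f\in\F^p$.
\end{lemma}
\begin{proof}
For $\beta\in\Gamma^n$ consider the entire function
$$u_\beta(z)=\prod_{j=1}^n\Bigl(\sigma(z_j)\sum_{\gamma\in\Gamma}\frac{a^j_\gamma}{z_j-\beta_j-\gamma}\Bigr),$$
which satisfies $Du_\beta(\gamma)=a_{\gamma-\beta}$. Write $x=z_j-\beta_j$. The identity
$$\frac1{x-\gamma}=\frac1x+\frac\gamma{x^2}+\frac{\gamma^2}{x^3}+\frac{\gamma^3}{x^3(x-\gamma)}$$
and \eqref{moments} give
$$\sum_\gamma\frac{a^j_\gamma}{x-\gamma}=\frac1{x^3}\sum_\gamma\frac{a^j_\gamma\gamma^3}{x-\gamma}.$$
We use the left side when $|x|\le1$ and the right side otherwise. As $\dist(z_j,\Gamma)\le|x-\gamma|$, estimate \eqref{sigma} yields
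$$|u_\beta^*(z)|\lesssim\prod_{j=1}^n(1+|z_j-\beta_j|)^{-3}.$$
This bound has uniformly bounded integral in $z$ and uniformly bounded sum in $\beta$. Hence $f=\sum_\beta b_\beta u_\beta$ converges locally uniformly, belongs to $\F^p$, and has the required trace.
\end{proof}

The next lemma is an averaged form of the Cauchy transform condition in \cite{BMO}.

\begin{lemma}\label{cancel}
Let $\psi\in C_c^\infty(\C^n)$ and $1\le p\le\infty$. Let $(t_\gamma)_{\gamma\in\Gamma^n}$ be bounded by $1$ and independent of one of the coordinates $\gamma_j$. Then, for $f\in\F^p$ and $R\ge1$,
$$\Bigl|\sum_{\gamma\in\Gamma^n}\psi(\gamma/R)\,t_\gamma\,Df(\gamma)\Bigr|\lesssim R^{2n/p'-1}\|f\|_p .$$
\end{lemma}
\begin{proof}
We may assume that $j=1$. Fix $\gamma'=(\gamma_2,\dots,\gamma_n)$. The meromorphic function
$$G(x)=\frac{f(x,\gamma')}{\sigma(x)\sigma'(\gamma_2)\cdots\sigma'(\gamma_n)}$$
has residue $Df(\gamma_1,\gamma')$ at $\gamma_1\in\Gamma$. By the Cauchy--Green formula,
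$$\sum_{\gamma_1\in\Gamma}\psi(\gamma/R)Df(\gamma)=-\frac1{\pi R}\int_\C G(x)\,\frac{\partial\psi}{\partial\bar z_1}\Bigl(\frac xR,\frac{\gamma'}R\Bigr)dV(x).$$
We have $|G(x)|\simeq|f^*(x,\gamma')|/\dist(x,\Gamma)$, and $1/\dist(x,\Gamma)$ is integrable over each unit square. Summing over $\gamma'$, we bound the expression in the statement by a constant times
$$\frac1R\sum_{\beta\in\Gamma^n,\ |\beta|\le CR}\ \sup_{|z-\beta|\le1}|f^*(z)|.$$
H\"older's inequality and \eqref{PP} finish the proof.
\end{proof}

\section{The Cauchy transform on a sequence}
We return to the ball. Let $\Lambda$ be weakly interpolating for $A^p_\alpha$, where $1<p<\infty$, and consider the discrete transform
$$\Cau_\Lambda h=(\Cau h)|\Lambda .$$
By Lemma~\ref{carl} and the boundedness of the continuous transform, $\Cau_\Lambda$ maps $L^q(\nu_\alpha)$ boundedly into $\ell^q(\mu)$ for all $1<q<\infty$. Put
$$\eta=\min\Bigl\{\frac12,\frac{p-1}2\Bigr\},\qquad J=\Bigl[\frac p{1+\eta},2p\Bigr]\subset(1,\infty).$$
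By the Riesz--Thorin theorem there is a common bound $A$ for the norms of $\Cau$ and $\Cau_\Lambda$ when $q\in J$.

We now improve the integrability of the Lagrange functions at the expense of a small error in their values. The use of the Schwarz lemma below follows \cite{IS}.

\begin{lemma}\label{correct}
Let $0<\varepsilon<\eta$ and $r=p/(1-\varepsilon)$. The functions $f_\lambda=\Cau(g_\lambda|g_\lambda|^{-\varepsilon})$ belong to $A^r_\alpha$ and satisfy
$$\|f_\lambda\|_r\le C\,d(\lambda)^{s/r},\qquad\bigl\|f_\lambda|\Lambda-\one_\lambda\bigr\|_{\ell^r(\mu)}\le C\,\varepsilon\,d(\lambda)^{s/r},$$
where $C$ depends on neither $\lambda$ nor $\varepsilon$.
\end{lemma}
\begin{proof}
Fix $\lambda$. In this proof all norms are taken with respect to the rescaled measures $d(\lambda)^{-s}\nu_\alpha$ and $\tilde\mu=d(\lambda)^{-s}\mu$. The operators $\Cau$ and $\Cau_\Lambda$ are kept as they are, and their norms do not change. Now $\|g_\lambda\|_p\le K$ and $\|\one_\lambda\|_q=1$ for all $q$. We must show that $\|f_\lambda\|_r\le C$ and $\|f_\lambda|\Lambda-\one_\lambda\|_r\le C\varepsilon$.

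For complex $\tau$ with $|\tau|<\eta$ define
$$h_\tau=g_\lambda|g_\lambda|^{-\tau},\qquad q(\tau)=\frac p{1-\re\tau}\in J,$$
with $h_\tau=0$ where $g_\lambda=0$. Then
$$\|h_\tau\|_{q(\tau)}=\|g_\lambda\|_p^{1-\re\tau}\le K^2.$$
Taking $\tau=\varepsilon$ gives $\|f_\lambda\|_r\le AK^2$.

Let $b$ be a finitely supported sequence on $\Lambda$ with $\|b\|_{r'}=1$. On its support put
$$b_\tau=\frac b{|b|}\,|b|^{\,r'\left(1-\frac{1-\tau}p\right)},$$
and put $b_\tau=0$ elsewhere. Then $b_\varepsilon=b$ and $\|b_\tau\|_{q(\tau)'}=1$. Consider the finite sum
$$\Phi(\tau)=\int(\Cau_\Lambda h_\tau-\one_\lambda)\,b_\tau\,d\tilde\mu .$$
Each value of $\Cau_\Lambda h_\tau$ is the integral of $h_\tau$ against a bounded function, and $|h_\tau|\le1+|g_\lambda|^p$. So $\Phi$ is holomorphic for $|\tau|<\eta$. By H\"older's inequality, $|\Phi|\le AK^2+1$. Moreover $\Phi(0)=0$, because $\Cau g_\lambda=g_\lambda$ and $g_\lambda|\Lambda=\one_\lambda$. The Schwarz lemma gives
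$$\Bigl|\int(f_\lambda|\Lambda-\one_\lambda)\,b\,d\tilde\mu\Bigr|=|\Phi(\varepsilon)|\le\frac{AK^2+1}\eta\,\varepsilon .$$
It remains to take the supremum over $b$.
\end{proof}

\section{Proofs}
We begin with the ball, where it only remains to combine Lemmas~\ref{sum} and~\ref{correct}.

\begin{proof}[Proof of Theorem~\ref{ball}]
Clearly (c) implies (b), and (b) implies (a) by \eqref{const}. Assume (a). By Lemma~\ref{carl}, restriction is bounded from $A^q_\alpha$ to $\ell^q(\mu)$ for every $1\le q<\infty$.

For $1\le q<p$ a right inverse is given by $c\mapsto\sum c_\lambda\kappa_\lambda g_\lambda$. It is bounded by Lemma~\ref{sum} with $r=p$ if $q>1$, and by the proof of Lemma~\ref{carl} if $q=1$.

To reach $p$, let $\varepsilon$, $r$ and $f_\lambda$ be as in Lemma~\ref{correct}, and put $e_\lambda=f_\lambda|\Lambda-\one_\lambda$. Let $p_1=p(1+\varepsilon/2)$ and $p\le q\le p_1$. Since $r\ge p(1+\varepsilon)$, we have $r-q\ge\varepsilon/2$, and both $q$ and $r$ lie in $J$. For $c\in\ell^q(\mu)$ define the corrected Lagrange series and its error by
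$$Ec=\sum_{\lambda\in\Lambda}c_\lambda\kappa_\lambda f_\lambda,\qquad Tc=\sum_{\lambda\in\Lambda}c_\lambda\,(\kappa_\lambda|\Lambda)\,e_\lambda .$$
By Lemma~\ref{sum} with $\omega=\nu_\alpha$, the first series converges in $A^q_\alpha$, hence pointwise in $\B$, and $E:\ell^q(\mu)\to A^q_\alpha$ is bounded. As $\kappa_\lambda(\lambda)=1$, we have
$$(Ec)|\Lambda=c+Tc .$$
Now apply Lemma~\ref{sum} with $\omega=\mu$ and $u_\lambda=e_\lambda/(C\varepsilon)$. With constants independent of $\varepsilon$ and $q$, we obtain
$$\|T\|_{\ell^q(\mu)\to\ell^q(\mu)}\lesssim\varepsilon\cdot\varepsilon^{-1/q'}=\varepsilon^{1/q}\le\varepsilon^{1/(2p)}.$$
Fix $\varepsilon$ so small that this norm is at most $1/2$. Then $I+T$ is invertible on $\ell^q(\mu)$, and $E(I+T)^{-1}$ is a bounded linear right inverse of the restriction.
\end{proof}

In $\C^n$ there are no bounded holomorphic factors like $\kappa_\lambda$, and we correct the Lagrange functions with a slowly varying cut-off instead.

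\begin{proof}[Proof of Theorem~\ref{fock}(i)]
We may assume that $p>1$, so that $2n\le p'<\infty$. Let $\Lambda$ be weakly interpolating, and hence separated. Normalise the Lagrange functions so that $g_\lambda^*|\Lambda=\one_\lambda$ and $\|g_\lambda\|_p\le K$. For $L\ge1$ and $c\in\ell^p(\Lambda)$ put
$$\theta(z)=\max\Bigl\{0,1-\frac{\log(1+|z|)}L\Bigr\},\qquad H=\Bigl(\sum_\lambda|c_\lambda g_\lambda^*|^p\Bigr)^{1/p},$$
so that $\|H\|_{L^p}\le K\|c\|_{\ell^p}$. The supports of the functions $\theta(\cdot-\lambda)$ have bounded overlap. Therefore
$$h=\sum_\lambda c_\lambda\theta(\cdot-\lambda)g_\lambda^*$$
is dominated by a multiple of $H$, and $Ph=f^*$ for some $f\in\F^p$.

Write $f^*|\Lambda=c+Tc$. For $\lambda'\in\Lambda$ we have $c_{\lambda'}=\sum_\lambda c_\lambda\theta(\lambda'-\lambda)Pg_\lambda^*(\lambda')$, and so
$$Tc(\lambda')=\int k(\lambda',\zeta)\sum_\lambda c_\lambda g_\lambda^*(\zeta)\bigl(\theta(\zeta-\lambda)-\theta(\lambda'-\lambda)\bigr)\,dV(\zeta).$$
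We integrate the derivative of $\theta(\cdot-\lambda)$ along the segment from $\lambda'$ to $\zeta$ and use Minkowski's inequality. This gives
\begin{align*}
\Bigl(\sum_\lambda|\theta(\zeta-\lambda)-\theta(\lambda'-\lambda)|^{p'}\Bigr)^{1/p'}&\le\frac{|\zeta-\lambda'|}L\,\sup_{x\in\C^n}\Bigl(\sum_{|x-\lambda|\le e^L}\frac1{(1+|x-\lambda|)^{p'}}\Bigr)^{1/p'}\\
&\lesssim|\zeta-\lambda'|\,L^{-1/p},
\end{align*}
because the last sum is $O(L)$ when $\Lambda$ is separated and $p'\ge2n$. By H\"older's inequality,
$$|Tc(\lambda')|\lesssim L^{-1/p}\int|\zeta-\lambda'|\,e^{-\pi|\zeta-\lambda'|^2/2}H(\zeta)\,dV(\zeta).$$
The kernel here has bounded integral in $\zeta$ and bounded sum in $\lambda'$, so $\|Tc\|_{\ell^p}\lesssim L^{-1/p}\|c\|_{\ell^p}$. For large $L$ the operator $I+T$ is invertible, and $\Lambda$ is interpolating.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fock}(ii)]
We first show that $\Lambda_n$ is not interpolating. Let $\chi(\gamma)=\exp\bigl(\frac{2\pi i}n\sum_jj\re\gamma_j\bigr)$. For $\gamma\in\Gamma^n$ the average
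$$\frac1n\sum_{m=1}^n\exp\Bigl(\frac{2\pi i}n\sum_{j=1}^n(j-m)\re\gamma_j\Bigr)$$
equals $\chi(\gamma)$ if $\gamma\in\Lambda_n$ and vanishes otherwise. Its $m$th term does not depend on $\gamma_m$. Fix a non-zero real function $\psi\in C_c^\infty(\C^n)$. Lemma~\ref{cancel} gives
$$\Bigl|\sum_{\lambda\in\Lambda_n}\psi(\lambda/R)\chi(\lambda)Df(\lambda)\Bigr|\lesssim R^{2n/p'-1}\|f\|_p .$$
If $\Lambda_n$ were interpolating, \eqref{const} would provide $f$ with $Df(\lambda)=\psi(\lambda/R)\overline{\chi(\lambda)}$ on $\Lambda_n$ and $\|f\|_p\lesssim R^{2n/p}$. We would get $R^{2n}\lesssim R^{2n-1}$ for large $R$, which is absurd.

We turn to weak interpolation. Since $\Lambda_n$ is a group and translations act isometrically, it is enough to find one $f\in\F^p$ with $Df|\Lambda_n=\one_0$. We expand integrable functions on the torus $(\C/\Gamma)^n$ in the characters $\exp(-2\pi i\re\sum_j\gamma_j\xi_j)$, $\gamma\in\Gamma^n$.

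Let $\rho$ be a smooth real function supported in $\{x\in\C:|x|<1/2\}$ and equal to $1$ near $0$. Define two smooth functions on $\C/\Gamma$ by
$$v_0(x)=\bar x\rho(x),\qquad v_1(x)=1-\rho(x)$$
on the unit square centred at $0$. Both functions, and all their derivatives $\partial^m/\partial x^m$, vanish at $0$. Their Fourier coefficients therefore satisfy \eqref{moments}. Also $|v_0|^2+|v_1|^2$ equals $|x|^2$ near $0$ and has no other zero.

For $I\in\{0,1\}^n$ put $v_I(\xi)=\prod_jv_{I_j}(\xi_j)$. With $e=(\frac1n,\dots,\frac1n)$, let
$$\Omega(\xi)=\sum_I|v_I(\xi)|^2=\prod_{j=1}^n\bigl(|v_0(\xi_j)|^2+|v_1(\xi_j)|^2\bigr),\qquad W(\xi)=\frac1n\sum_{m=0}^{n-1}\Omega(\xi-me).$$
We have $W(\xi)=0$ exactly when each of $0,\frac1n,\dots,\frac{n-1}n$ occurs among the coordinates of $\xi$. Thus $W$ has $n!$ zeros. Near such a zero $\xi^0$, the $m$th term of $W$ is comparable to $|\xi_j-\xi^0_j|^2$, where $j$ is the index with $\xi_j^0=m/n$. Hence $W(\xi)\simeq|\xi-\xi^0|^2$. Moreover $v_I(\xi^0)=0$. It follows that $y_I=\overline{v_I}/W$ is smooth away from the zeros of $W$, and that near each zero
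$$|\nabla^ly_I(\xi)|\lesssim|\xi-\xi^0|^{-1-l},\qquad l=0,1,\dots,2n.$$

Cut $y_I$ smoothly into pieces supported where $|\xi-\xi^0|\simeq2^{-j}$, plus a smooth remainder. After integration by parts, the $j$th piece has Fourier coefficients
$$O\bigl(2^{-j(2n-1)}\min\{1,(2^{-j}|\gamma|)^{-2n}\}\bigr).$$
Summing in $j$, we see that the coefficients of $y_I$ are $O((1+|\gamma|)^{1-2n})$. They belong to $\ell^p$ because $p>2n/(2n-1)$.

Lemma~\ref{ext}, applied to each product $v_Iy_I$, now gives $f\in\F^p$ such that $Df$ is the sequence of Fourier coefficients of
$$\sum_Iv_Iy_I=\Omega/W.$$
Averaging a function over the translations by $me$, $0\le m<n$, keeps its coefficients on $\Lambda_n$ and removes the others. Since $W$ is invariant under these translations, the average of $\Omega/W$ is $1$. Hence $Df|\Lambda_n=\one_0$.
\end{proof}

The last proof is independent of the others. Its closest precedent is the work of Chalmoukis and Dayan \cite{CD}, who found interpolating sequences for $H^2(\D^2)$ whose associated measure is not Carleson. The averaging argument at the end is of the kind used by Varopoulos \cite{Va} and by Amar to deduce Carleson conditions from interpolation.

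\begin{proof}[Proof of Theorem~\ref{bidisc}]
For $j\ge1$ let $Z_j=\{z\in\D:z^{2^j}=1/2\}$, and put
$$b(x)=\frac{2x-1}{2-x},\qquad B_j(z)=\prod_{1\le i<j}b\bigl(z^{2^i}\bigr).$$
The Blaschke product $B_j$ vanishes on $Z_1\cup\dots\cup Z_{j-1}$. Since $|b(x)|\ge b(|x|)$, on $Z_j$ we have
$$|B_j|\ge\prod_{m\ge1}b\bigl(2^{-2^{-m}}\bigr)=c_0>0.$$
For $a\in Z_j$ the function
$$G_a(z)=\frac{B_j(z)}{B_j(a)}\cdot\frac1{2^j}\sum_{m=0}^{2^j-1}\Bigl(\frac za\Bigr)^m$$
is bounded by $2/c_0$ in $\D$, equals $1$ at $a$, and vanishes at all other points of $Z_1\cup\dots\cup Z_j$. Define
$$S_l=\bigcup_{j=1}^lZ_j\times Z_{l+1-j},\qquad l\ge1.$$
Let $\lambda$ belong to the $j$th of these products. Then $G_{\lambda_1}(z_1)G_{\lambda_2}(z_2)$ equals $1$ at $\lambda$ and vanishes on the rest of the $j$th product. Its first factor vanishes on the products of smaller index, and its second factor on those of larger index. So the sets $S_l$ have Lagrange functions bounded by $4/c_0^2$. On the other hand $\sum_{a\in Z_j}d(a)=2^j(1-4^{-2^{-j}})\ge1$, whence
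$$m_l:=\sum_{\lambda\in S_l}d(\lambda_1)d(\lambda_2)\ge l .$$

We now move the sets $S_l$ far apart. Given automorphisms $\phi_l$ of $\D$, let $Y_l=\phi_l(Z_1\cup\dots\cup Z_l)$, and let $\Theta_l$ be the finite Blaschke product with zero set $Y_l$. Choosing $\phi_l(0)$ inductively close enough to the circle, we arrange that $|\Theta_i|\ge1-2^{-i-l}$ on $Y_l$ whenever $i\ne l$. The Blaschke product with zero set $\bigcup_{i\ne l}Y_i$ then converges and has modulus at least $1/2$ on $Y_l$. Multiplying the transplanted Lagrange functions by it, we see that
$$\Lambda=\bigcup_{l\ge1}\{(\phi_l(z_1),z_2):z\in S_l\}$$
is weakly interpolating for $H^\infty(\D^2)$. A further multiplication by $\prod_{i=1}^2\bigl(d(\lambda_i)/(1-\overline{\lambda_i}z_i)\bigr)^{2/p}$ shows that it is weakly interpolating for every $H^p(\D^2)$.

Suppose that $\Lambda$ is interpolating for some $2<p\le\infty$. The maps $f\mapsto f(\phi_l(z_1),z_2)\phi_l'(z_1)^{1/p}$ are isometries that preserve the weighted norm of the data, so \eqref{const} holds on all the sets $S_l$ with a single constant $M$. For each choice of signs $\epsilon\in\{\pm1\}^{S_l}$ take $f_\epsilon$ with $f_\epsilon|S_l=\epsilon$ and
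$$\|f_\epsilon\|_2\le\|f_\epsilon\|_p\le Mm_l^{1/p}.$$
Let $\mathbb E$ denote the average over $\epsilon$ and put $u_\lambda=\mathbb E(\epsilon_\lambda f_\epsilon)$. Then $u_\lambda(\lambda)=1$, so $\|u_\lambda\|_2^2\ge d(\lambda_1)d(\lambda_2)$. By Bessel's inequality,
$$m_l\le\sum_{\lambda\in S_l}\|u_\lambda\|_2^2\le\mathbb E\|f_\epsilon\|_2^2\le M^2m_l^{2/p}.$$
As $p>2$, this contradicts $m_l\to\infty$.
\end{proof}

\end{document}
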